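\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\var}{var}

\title[Pants complexes and moduli spaces in large genus]{On the convexity of pants complexes and the Weil--Petersson diameter in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pants graph of a subsurface embeds in the pants graph of the ambient surface. Aramayona, Parlier and Shackleton conjectured that the image is totally geodesic. We disprove this conjecture: every surface of large genus $g$ has a connected subsurface whose pants graph is distorted by a factor of at least $c\log g$. Our examples also show that Brock's comparison between pants distance and hyperbolic volume cannot be made independent of the surface. By the same counting principle we prove that the Weil--Petersson diameter of the moduli space $\MM_g$ has order $\sqrt g\log g$, which closes the gap in the estimates of Cavendish and Parlier.
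\end{abstract}

\maketitle

\textbf{2020 MSC classification: 57 K 20, 32 G 15, 30 F 60, 05 C 30}

\section{Definitions and statements}

\subsection{Motivation}
The pants complex of Hatcher and Thurston \cite{HT} remembers the surface it comes from. Margalit \cite{Mar} proved that its automorphisms are mapping classes, outside low complexity. Funar and Nguyen \cite{FN} determined the automorphisms of the asymptotic pants complex of an infinite planar surface, by exhausting it with the pants complexes of compact subsurfaces. Aramayona \cite{Ara} showed that injective simplicial maps between pants graphs come from subsurfaces, again outside low complexity. The combinatorics of these subcomplexes is thus well understood. Much less is known about their metric.

The metric matters because of two theorems of Brock \cite{Br1,Br2}. The pants graph is quasi-isometric to Teichm\"uller space with the Weil--Petersson metric, and the translation length of a pseudo-Anosov class on it is comparable to the volume of the mapping torus. In the Weil--Petersson completion the strata of noded surfaces are convex (see \cite{Wol}). Aramayona, Parlier and Shackleton \cite{APS1} conjectured the combinatorial counterpart, namely that the pants graph of a subsurface is totally geodesic.

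This is known for Farey graphs \cite{APS1} and for products of Farey graphs \cite{APS2,TZ}. Further cases, for the graph in which disjoint moves may be made simultaneously, are treated in \cite{ALPS}. The analogous statement for flip graphs of triangulations holds in general, by work of Disarlo and Parlier \cite{DP}.

The pants graph also gives the best known upper bound for the size of moduli space. Cavendish and Parlier \cite{CP} proved that the Weil--Petersson diameter of $\MM_g$ lies between constant multiples of $\sqrt g$ and $\sqrt g\log g$, and left the true order open. For the Teichm\"uller metric on the thick part the order is $\log g$, by Rafi and Tao \cite{RT}.

In this article we settle both questions. The convexity conjecture is false on every surface of large genus, and the upper bound of Cavendish and Parlier is sharp.

\subsection{The pants graph and its strata}
Surfaces are compact, connected and oriented, and may have boundary. Curves are simple, essential and non-peripheral, and are usually taken up to isotopy. The letters $c$ and $C$ denote positive universal constants, which may change from line to line.

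\begin{definition}
Let $\gamma$ be a curve of a pants decomposition $P$ of $S$. The component of $S-(P-\gamma)$ containing $\gamma$ is a one-holed torus or a four-holed sphere. An \emph{elementary move} supported in this component replaces $\gamma$ by a curve of the component which meets it once or twice, respectively. The \emph{pants graph} $\PP(S)$ has the pants decompositions as vertices and the elementary moves as edges.
\end{definition}

The pants graph is connected \cite{HT}. We also allow simultaneous moves, as in \cite{CP,RT,ALPS}.

\begin{definition}
For $1\le p\le\infty$, let $d_p^S$ be the path metric on the vertices of $\PP(S)$ in which $k$ simultaneous elementary moves with disjoint supports have length $k^{1/p}$. The \emph{translation length} of a mapping class $f$ is
\[\tau_p^S(f)=\lim_{k\to\infty}\frac1k\,d_p^S(P,f^kP).\]
\end{definition}

The limit does not depend on $P$. The metric $d_1^S$ is the usual distance in $\PP(S)$.

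\begin{definition}
The \emph{stratum} of a multicurve $Q$ is the subgraph of $\PP(S)$ spanned by the decompositions containing $Q$. It is \emph{totally geodesic} if it contains every geodesic of $\PP(S)$ joining two of its vertices.
\end{definition}

Let $Y\subset S$ be an essential subsurface, and let $Q$ consist of the curves of $\partial Y$ and a pants decomposition of the complement. Then $P\mapsto P\cup Q$ identifies $\PP(Y)$ with the stratum of $Q$. The conjecture of \cite{APS1} would imply that this map preserves distances.

\subsection{The Weil--Petersson metric}\label{WP}
Let $\MM_g$ be the moduli space of closed hyperbolic surfaces of genus $g$. We use two standard descriptions of the Weil--Petersson metric.

First, a smooth path in Teichm\"uller space is represented by a smooth path $h_t$ of hyperbolic metrics on a fixed surface, starting at any prescribed representative, such that $\dot h_t$ is the real part of a holomorphic quadratic differential (see \cite{Tr}). We call such a path \emph{horizontal}. Set
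\[\sigma_t(x)=\max_{0\ne\xi\in T_xS}\frac{|\dot h_t(\xi,\xi)|}{h_t(\xi,\xi)}.\]
Up to a universal factor, the Weil--Petersson speed $\|\dot h_t\|$ is the $L^2$ norm of $\sigma_t$ with respect to hyperbolic area.

Second, in the completion of Teichm\"uller space, the set of surfaces on which a multicurve $Q$ is pinched is convex. It is isometric to the product of the completed Teichm\"uller spaces of the components of $S-Q$, where boundary circles are regarded as punctures (see \cite{Wol}). We write $\tau_{\WP}(f)$ for the translation length of $f$ in this metric.

\subsection{The main results}

\begin{theorem}\label{thm1}
There is $g_0$ such that every surface $S$ of genus $g\ge g_0$ contains a connected essential subsurface $Y$, with a pseudo-Anosov class $f$ extended to $S$ by the identity, for which
\[\tau_p^Y(f)\ge c\,g^{1/p}\log g\qquad\text{and}\qquad\tau_p^S(f)\le C\,g^{1/p}\]
for all $1\le p\le\infty$.
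\end{theorem}

\begin{corollary}\label{cor1}
For large $g$ the embedding $\PP(Y)\to\PP(S)$ is not isometric for any of the metrics $d_p$. It shrinks some distances by a factor of at least $c\log g$. In particular, the conjecture of Aramayona, Parlier and Shackleton is false. Moreover, on some surface the stratum of a single nonseparating curve is not isometrically embedded.
\end{corollary}

Agol \cite{Ag} bounded the volume of a mapping torus $M_f$ by a universal multiple of the pants translation length. The next corollary shows that there is no universal bound in the other direction.

\begin{corollary}\label{cor2}
The classes $f$ of Theorem \ref{thm1}, viewed on the interior of $Y$, satisfy
\[\tau_1^Y(f)\ge c\log g\cdot\vol(M_f)\qquad\text{and}\qquad\tau_2^Y(f)\ge c\log g\cdot\tau_{\WP}(f).\]
\end{corollary}

Thus the pants graph can overestimate Weil--Petersson distances by an unbounded factor. It nevertheless gives the correct diameter of moduli space.

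\begin{theorem}\label{thm2}
For all $g\ge2$,
\[c\sqrt g\,\log g\le\diam_{\WP}(\MM_g)\le C\sqrt g\,\log g.\]
\end{theorem}

The upper bound is the theorem of Cavendish and Parlier \cite{CP}. We prove the lower bound.

Both theorems use a principle of Sleator, Tarjan and Thurston \cite{STT}, recalled in section \ref{prelim}: a local change of a graph carries on average a bounded amount of information. Li, Tromp and Zhang \cite{LTZ} used it to show that shortest sequences of moves between labelled trees need not preserve a common edge. Their result concerns a quotient of the planar pants graph, and does not give shortcuts in the pants graph itself.

In section \ref{homology} we find two multicurves $A,B$ with $O(g)$ crossings which fill a surface $Y$, such that any path in $\PP(Y)$ visiting most of their homology classes has length at least $cg\log g$. The reason is that such pairs far outnumber pants decompositions. Guth, Parlier and Young \cite{GPY} used the same kind of imbalance to show that random surfaces have no short pants decomposition. In section \ref{distortion} we force paths to make these visits, by twisting along $A$ and $B$. In the double of $Y$, on the other hand, both multicurves are within $O(g)$ moves of a single decomposition. This gives Theorem \ref{thm1}.

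Theorem \ref{thm2} is proved in section \ref{nets}, where we follow a Weil--Petersson path of length $\ell$ by $O(g+\ell\sqrt g)$ local changes of a graph.

We do not estimate $g_0$, and we do not know whether $\log g$ is the largest possible distortion. Our method does not decide whether all strata of planar surfaces are totally geodesic.

\section{Preliminaries}\label{prelim}

\subsection{Local changes of graphs}
Fix an integer $\Delta$. A \emph{ported graph} is a finite set of vertices, each carrying \emph{ports} labelled by distinct elements of $\{1,\dots,\Delta\}$, together with a partial pairing of the ports. The pairs are the \emph{edges} and the unpaired ports are the \emph{legs}.

\begin{definition}
A \emph{rule} consists of a connected ported graph $L$, a ported graph $L'$ which may be empty, and a bijection between their legs. The vertices of both graphs are numbered. An \emph{occurrence} of the rule in a ported graph $G$ is an injection from the vertices of $L$ to those of $G$ which preserves the sets of port labels and sends edges to edges. The corresponding \emph{step} removes these vertices and inserts a new copy of $L'$, whose legs inherit the pairings which the legs of $L$ had in $G$.
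\end{definition}

A \emph{derivation} is a finite sequence of steps. Two consecutive steps can be interchanged if the second removes no vertex created by the first. Derivations related by such interchanges are \emph{equivalent}, and they end at the same graph. A list of rules may contain repetitions, which count as different rules.

\begin{lemma}[Sleator--Tarjan--Thurston \cite{STT}]\label{count}
For each finite list of rules there is a constant $D$ such that a ported graph with $m$ vertices has at most $D^{m+k}$ inequivalent derivations of length at most $k$.
\end{lemma}

\begin{proof}
Consider a derivation. Tag every vertex which appears in it by the rule which removes it and by its position in the graph $L$ of that rule. Vertices which are never removed get a blank tag. Call an occurrence in the current graph \emph{ready} if each of its vertices is tagged by this rule and by its position in this occurrence. The next step of the derivation is always ready.

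Conversely, every ready occurrence is one of the remaining steps. Let $v,v'$ be two of its vertices which are joined by an edge of $L$. Consider the first step which removes one of them, say $v$. By the tag of $v$, the port in question lies on an edge of the occurrence used by that step. This port still leads to $v'$, so the step removes $v'$ too. As $L$ is connected, a single step removes all vertices of the ready occurrence, and the tags identify the step with the occurrence. It uses only current vertices, so it can be moved in front of the other remaining steps.

List the vertices of the initial graph in a fixed order, and append new vertices to the list as they are created. Reorder the derivation by always performing the ready occurrence which contains the earliest possible vertex. The result is determined by the sequence of tags along the list. This is a word in a fixed finite alphabet, whose length is at most a fixed multiple of $m+k$.
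\end{proof}

\subsection{Trivalent graphs}

\begin{lemma}\label{trivalent}
Up to isomorphism:
\begin{enumerate}
\item there are at most $C^m m^{m/2}$ connected ported graphs with $m$ vertices in which every vertex has the ports $1,2,3$;
\item for even $m$, there are at least $C^{-m}m^{m/2}$ connected trivalent graphs with $m$ vertices, without legs or port labels.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $2^{3m}(3m)^{3m/2}$ partial pairings of $3m$ ports. An automorphism of a connected ported graph which fixes a vertex is trivial, so each isomorphism class arises at least $(m-1)!$ times. This proves (1).

For (2), add a perfect matching to a cycle of length $m$, allowing multiple edges. There are $(m-1)(m-3)\cdots1$ matchings. A matching is recovered from the resulting graph and a based, directed Hamiltonian cycle in it. Each graph has at most $m3^m$ such cycles.
\end{proof}

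\subsection{Annular projections}\label{annular}
Let $\gamma$ be a curve on a surface $Y$, and let $x,y$ be multicurves which cross it. We write $d_\gamma(x,y)$ for the diameter of the union of their projections to the annular complex of $\gamma$ (see \cite{MM}, section 2). It satisfies the triangle inequality. A pants decomposition crosses $\gamma$ exactly when it does not contain $\gamma$. For a multicurve $A$, let $T_A$ be the product of the Dehn twists along its components.

There is a constant $M=M(Y)\ge1$ with the following properties.
\begin{itemize}
\item[(A1)] We have $d_\gamma(x,y)\le M$ if $x$ and $y$ share a component which crosses $\gamma$, or if they are adjacent pants decompositions which both cross $\gamma$.
\item[(A2)] If $\gamma$ is a component of $A$ and $x$ crosses $\gamma$, then $d_\gamma(x,T_A^Nx)\ge|N|-M$ for all $N\in\Z$.
\item[(A3)] Let $\gamma\in A$ and $\gamma'\in A'$ be intersecting components of two multicurves, and let $x$ cross both curves. Then $d_\gamma(x,A')\le M$ or $d_{\gamma'}(x,A)\le M$.
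\end{itemize}
The first two are basic properties of annular projections \cite{MM}. The third is Behrstock's inequality \cite{Beh}. The dependence of $M$ on $Y$ will play no role.

\section{Paths in the pants graph and homology}\label{homology}

In this section all homology groups have coefficients in $\Z/2$.

\subsection{Standard moves}
A curve admits infinitely many elementary moves, so Lemma \ref{count} does not apply directly. We show that finitely many moves suffice to account for homology classes.

Fix a pair of pants $\Pi$ whose boundary circles are numbered $1,2,3$ and are parametrized by the unit circle, compatibly with the orientation.

\begin{definition}
A \emph{parametrized decomposition} of $Y$ is a pants decomposition, realized by actual curves, together with an orientation preserving homeomorphism from $\Pi$ onto each piece of the cut surface. The two resulting parametrizations of each curve must differ by complex conjugation.
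\end{definition}

Every pants decomposition can be parametrized, even with prescribed parametrizations of $\partial Y$. The dual graph of a parametrized decomposition is a connected ported graph with $|\chi(Y)|$ vertices. It determines the surface and the parametrized decomposition up to homeomorphism.

Let $L$ be such a ported graph with exactly one edge. The corresponding surface $W_L$ is a one-holed torus or a four-holed sphere with parametrized boundary. Let $\mathcal H_L$ be the group of its homeomorphisms which fix the boundary pointwise. Each $\psi\in\mathcal H_L$ has a variation
\[\var_\psi:H_1(W_L,\partial W_L)\to H_1(W_L),\qquad[a]\mapsto[\psi(a)-a].\]
We have $\var_{\phi\psi}=\var_\phi+\phi_*\var_\psi$, and there are finitely many possible variations. Hence the elements with zero variation form a subgroup $\mathcal K_L$ of finite index.

Consider the parametrized decompositions of $W_L$ which induce the given parametrization of its boundary. They form finitely many $\mathcal H_L$-orbits, since an orbit is determined by a ported graph with labelled legs. So they form finitely many $\mathcal K_L$-orbits. Choose a representative of each.

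If $\gamma$ is a curve of a parametrized decomposition of $Y$, then the pieces adjacent to $\gamma$, glued along $\gamma$ only, are identified with some $W_L$. A \emph{standard move} replaces these pieces by one of the chosen representatives. It need not be an elementary move. The standard moves define a finite list of rules on dual graphs, independent of $Y$. Standard moves on disjoint sets of pieces commute, so equivalent derivations create the same curves in $Y$.

\begin{lemma}\label{standard}
Let $P_0,\dots,P_k$ be an edge path in $\PP(Y)$, and parametrize $P_0$. There is a sequence of $k$ standard moves starting from $P_0$ whose curves represent the same classes in $H_1(Y)$ as the curves of the path.
\end{lemma}

\begin{proof}
Realize the first move inside the corresponding $W_L$, and parametrize the new pieces. Some $\psi\in\mathcal K_L$ carries them to a chosen representative. Extend $\psi$ to $Y$ by the identity. This is possible even if some boundary circles of $W_L$ are glued together in $Y$. The extension acts trivially on $H_1(Y)$, because $\var_\psi=0$.

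Now $\psi(P_1)$ is obtained from $P_0$ by a standard move. The path $\psi(P_1),\dots,\psi(P_k)$ has the same homology classes as $P_1,\dots,P_k$, and we conclude by induction.
\end{proof}

\subsection{A family of plumbings}\label{plumbings}
Let $n$ be large, and let $V=V_0\sqcup V_1$ with $|V_0|=|V_1|=n$. By \cite{MSS} there is a $3$-regular bipartite multigraph $\G_0$ on $V$ whose second largest eigenvalue is at most $2\sqrt2$. Thus, if a function $u$ on $V$ with mean $\bar u$ changes by at most $2$ along each edge of $\G_0$, then
\begin{equation}\label{poincare}
\sum_{v\in V}(u(v)-\bar u)^2\le\frac{4\cdot3n}{3-2\sqrt2}<72n.
\end{equation}

Let $\mathcal F_n$ be the set of simple graphs on $V$ obtained by adding nine perfect matchings between $V_0$ and $V_1$ to $\G_0$ and forgetting multiplicities. These graphs are connected and have degrees at most $12$. Each arises from at most $12^{9n}$ choices of matchings, so
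\begin{equation}\label{many}
|\mathcal F_n|\ge(n!)^9/12^{9n}=n^{9n+o(n)}.
\end{equation}

For $\G\in\mathcal F_n$ take an oriented annulus with core $\gamma_v$ for each $v\in V$. Plumb the annuli along the edges of $\G$, respecting orientations, so that $\gamma_v$ and $\gamma_{v'}$ cross once if $v,v'$ are adjacent and are disjoint otherwise. We fix one such surface $Y_\G$ for each $\G$, and set
\[A=\bigcup_{v\in V_0}\gamma_v,\qquad B=\bigcup_{v\in V_1}\gamma_v.\]
The surface $Y_\G$ is a regular neighbourhood of the four-valent graph $A\cup B$. If $\G$ has $e$ edges, then $|\chi(Y_\G)|=e\le12n$. A pants decomposition of $Y_\G$ therefore has at most $12n$ pieces and at most $18n$ curves.

\begin{definition}
A path in $\PP(Y_\G)$ \emph{visits} $v\in V$ if one of its decompositions contains a curve homologous to $\gamma_v$.
\end{definition}

\begin{proposition}\label{long}
There is $c_0>0$ such that, for all large $n$, some $\G\in\mathcal F_n$ has the following property. Every edge path in $\PP(Y_\G)$ which visits all but at most $n/100$ elements of $V$ has length greater than $c_0n\log n$.
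\end{proposition}

\begin{proof}
Let $k=c_0n\log n$, where $c_0<1$. Suppose that $\G$ admits such a path of length at most $k$. Replace the path by a sequence of standard moves, using Lemma \ref{standard}. We record the following data.
\begin{enumerate}
\item The initial ported graph. By Lemma \ref{trivalent} there are at most $n^{6n+o(n)}$ possibilities.
\item The equivalence class of the derivation. By Lemma \ref{count} there are at most $D^{12n+k}$ possibilities, with $D$ universal. The data so far determine a surface with a list of at most $18n+k$ curves.
\item For each $v\in V$, either a curve of the list homologous to $\gamma_v$, or the fact that $v$ is not visited. There are at most $(18n+k+1)^{2n}=n^{2n+o(n)}$ possibilities.
\item The neighbours in $\G$ of each vertex which is not visited. There are at most $(n+1)^{12n/100}$ possibilities.
\end{enumerate}
These data determine $\G$, because two visited vertices are adjacent exactly when their curves have odd intersection number. So the number of such graphs is at most
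\[n^{(8.12+c_0\log D)n+o(n)}.\]
If $c_0\log D<1/2$ and $n$ is large, this is less than $|\mathcal F_n|$, by \eqref{many}.
\end{proof}

\section{The distortion of $\PP(Y)$}\label{distortion}

Let $\G$ be given by Proposition \ref{long}. Write $Y=Y_\G$ and $K=c_0n\log n$, with $n$ so large that $K\ge1$. Let $M=M(Y)$ be as in section \ref{annular}. Choose an \emph{even} integer $N>(K+3)M$ and set
\[f=T_A^N\,T_B^{-N}.\]
Since $A$ and $B$ fill $Y$, the class $f$ is pseudo-Anosov by Penner's theorem \cite{Pen}.

\subsection{The translation length in $Y$}
Define multicurves $A_j$, for $j\in\Z$, by
\[A_{-1}=B,\qquad A_0=A,\qquad A_{j+1}=T_{A_j}^{(-1)^jN}(A_{j-1}).\]
Then $A_1=f(B)$ and $A_2=f(A)$, and so $A_{j+2}=f(A_j)$ for all $j$. We call $v\in V$ even or odd according as it lies in $V_0$ or $V_1$. The components of $A_j$ are curves $\gamma_{v,j}$, indexed by the vertices $v$ of the same parity as $j$. If $v$ and $v'$ are adjacent, then $\gamma_{v,j}$ crosses $\gamma_{v',j\pm1}$ once. As $N$ is even, $\gamma_{v,j}$ is homologous to $\gamma_v$ modulo $2$.

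\begin{definition}
Let $\gamma$ be a component of $A_j$. A pants decomposition $P$ of $Y$ is \emph{before} $\gamma$ if $\gamma\notin P$ and $d_\gamma(P,A_{j-1})\le M$. It is \emph{after} $\gamma$ if $\gamma\notin P$ and $d_\gamma(P,A_{j+1})\le M$.
\end{definition}

\begin{lemma}\label{order}
Let $\gamma$ be a component of $A_j$.
\begin{enumerate}
\item If $P$ is before $\gamma$ and $P'$ is after $\gamma$, then every edge path of length at most $K$ from $P$ to $P'$ has a vertex containing $\gamma$. In particular, $P$ and $P'$ are neither equal nor adjacent.
\item If $\gamma'\in A_{j+1}$ crosses $\gamma$, then every pants decomposition is after $\gamma$ or before $\gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the path in (1) avoids $\gamma$, then $d_\gamma(P,P')\le KM$ by (A1). With (A2) this gives
\[N-M\le d_\gamma(A_{j-1},A_{j+1})\le(K+2)M,\]
contrary to the choice of $N$.

In (2), a decomposition containing $\gamma$ is before $\gamma'$, and one containing $\gamma'$ is after $\gamma$, by (A1). If it contains neither curve, then (A3) applies.
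\end{proof}

We measure the progress of a decomposition $P$ at the vertex $v$ by
\[\theta_P(v)=\sup\{\,j:\ P\text{ is not before }\gamma_{v,j}\,\},\]
where $j$ has the parity of $v$.

\begin{lemma}\label{height}
The functions $\theta_P$ are finite and have the following properties.
\begin{enumerate}
\item $P$ is before $\gamma_{v,j}$ if $j>\theta_P(v)$, and after $\gamma_{v,j}$ if $j<\theta_P(v)$.
\item $|\theta_P(v)-\theta_P(v')|\le1$ if $v$ and $v'$ are adjacent in $\G$.
\item $|\theta_P(v)-\theta_{P'}(v)|\le2$ if $P$ and $P'$ are adjacent in $\PP(Y)$.
\item If $P$ contains $A_{2k}$, then $\theta_P$ equals $2k$ on $V_0$ and $2k-1$ on $V_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $P$ is not before $\gamma_{v,j}$, and let $v'$ be a neighbour of $v$. By Lemma \ref{order}(2), $P$ is after $\gamma_{v',j-1}$. By Lemma \ref{order}(1), it is not before this curve. Repeating the argument, $P$ is after $\gamma_{v,j-2}$, and so neither $P$ nor any adjacent $P'$ is before $\gamma_{v,j-2}$. This gives (1), together with the inequalities
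\[\theta_P(v')\ge\theta_P(v)-1,\qquad\theta_{P'}(v)\ge\theta_P(v)-2\]
in $\Z\cup\{\pm\infty\}$.

If $P$ contains $A_{2k}$, then it is before no curve of $A_{2k}$. By (A1) it is before every curve of $A_{2k+1}$, and hence, by the argument above, before every curve of $A_j$ with $j>2k$. This gives (4). Since $\PP(Y)$ is connected, all the functions $\theta_P$ are finite. Now (2) and (3) follow by symmetry.
\end{proof}

\begin{proposition}\label{lower}
We have $\tau_p^Y(f)\ge c\,n^{1/p}\log n$ for all $1\le p\le\infty$.
\end{proposition}

\begin{proof}
Let $\bar\theta(P)$ be the mean of $\theta_P$. We claim that
\begin{equation}\label{claim}
\bar\theta(P')-\bar\theta(P)\ge100\quad\Longrightarrow\quad d_1^Y(P,P')>K.
\end{equation}
By Lemma \ref{height}(2) we may apply \eqref{poincare} to $u=\theta_{P'}-\theta_P$. The number of vertices with $u(v)<4$ is then at most $72n/96^2<n/100$. For any other vertex $v$, put $j=\theta_P(v)+2$. Then $P$ is before $\gamma_{v,j}$ and $P'$ is after it. By Lemma \ref{order}(1), a path of length at most $K$ from $P$ to $P'$ would visit all these vertices. This contradicts Proposition \ref{long} and proves \eqref{claim}.

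Let $P$ contain $A$, so that $f^kP$ contains $A_{2k}$. Along any edge path from $P$ to $f^kP$, the function $\bar\theta$ increases by $2k$ in total and by at most $2$ at each step. The path therefore contains $\lfloor2k/102\rfloor$ subpaths without common edges, on each of which $\bar\theta$ increases by at least $100$. By \eqref{claim}, $\tau_1^Y(f)\ge K/51$.

Finally, at most $18n$ moves can be made simultaneously in $Y$. Hence $d_p^Y\ge(18n)^{1/p-1}d_1^Y$, which gives the bound for every $p$.
\end{proof}

\subsection{Shortcuts in the double}
The double $DY$ of $Y$ along its boundary is a closed surface of genus $e+1\le12n+1$. Any surface $S$ of genus at least $12n+2$ is a connected sum $DY\#S'$, where $S'$ has positive genus. We form the sum along a small disc in the mirror copy of $Y$. Then $Y$ is an essential subsurface of $S$ with connected complement.

\begin{proposition}\label{upper}
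We have $\tau_p^S(f)\le C\,n^{1/p}$ for all $1\le p\le\infty$.
\end{proposition}

\begin{proof}
Cut $Y$ along one arc across each edge of the graph $A\cup B$. The pieces are $e$ discs, one around each crossing, which we call \emph{crosses}. In $DY$ the arcs double to curves and the crosses double to four-holed spheres. We may assume that the disc of the connected sum lies in one of these. The doubled arcs and the boundary of this disc then cut $S$ into a copy of $S'$ with a hole and $e$ \emph{blocks}. One block is a five-holed sphere and the others are four-holed spheres.

Fix once and for all a pants decomposition of each of the two model blocks, and take any decomposition of the remaining piece. Together with the cutting curves they form a pants decomposition $F$ of $S$.

For $v\in V$, let $W_v$ be obtained by gluing the blocks which meet $\gamma_v$ along the doubled arcs which cross $\gamma_v$. There are at most $12$ such blocks. So the triple $(W_v,F\cap W_v,\gamma_v)$ belongs to a finite list of topological types, independent of $n$. Since pants graphs are connected, there is a universal constant $C_1$ such that at most $C_1$ elementary moves inside $W_v$ transform $F$ into a decomposition containing $\gamma_v$.

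Each block meets exactly one component of $A$. The surfaces $W_v$ with $v\in V_0$ thus have disjoint interiors, and their sequences of moves can be run simultaneously. We obtain a decomposition $F_A\supset A$ with $d_p^S(F,F_A)\le C_1n^{1/p}$. As $T_A$ fixes $F_A$,
\[d_p^S(F,T_A^NF)\le2C_1n^{1/p},\]
whatever the value of $N$. The same holds for $T_B^{-N}$. Therefore $\tau_p^S(f)\le d_p^S(F,fF)\le4C_1n^{1/p}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1} and its corollaries}
Given $S$ of large genus $g$, take $n=\lfloor(g-2)/12\rfloor$. Theorem \ref{thm1} follows from Propositions \ref{lower} and \ref{upper}.

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $Q$ consist of $\partial Y$ and any pants decomposition of the complement of $Y$. Then $f^k(P\cup Q)=f^kP\cup Q$. For large $k$, Theorem \ref{thm1} gives
\[d_p^Y(P,f^kP)\ge c\log g\cdot d_p^S(P\cup Q,f^kP\cup Q)>0.\]

For the last assertion, let $Q_0$ consist of all components of $\partial Y$ but one, together with a maximal nonseparating multicurve in the complement of $Y$. Choose $Q\supset Q_0$. Cutting $S$ along $Q_0$ gives a connected surface $S_0$, which is the union of $Y$ and a planar surface attached along one curve. Fill all but one of the free boundary circles of this planar surface with discs. This sends pants decompositions to pants decompositions, after trivial, peripheral and repeated curves are discarded. It sends an edge to an edge or to a vertex. We obtain a $1$-Lipschitz retraction $\PP(S_0)\to\PP(Y)$ (compare \cite{ALPS}), so $\PP(Y)\to\PP(S_0)$ is isometric.

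Hence $\PP(S_0)\to\PP(S)$ is not isometric. This map is a composition of inclusions of strata of single nonseparating curves, obtained by regluing the curves of $Q_0$ one at a time. One of these inclusions is not isometric.
\end{proof}

The same retraction shows that the pants graphs of compact connected subsurfaces embed isometrically in the planar asymptotic pants graph of \cite{FN}. By Theorem \ref{thm1}, on a surface of infinite genus such embeddings have arbitrarily large distortion.

\begin{proof}[Proof of Corollary \ref{cor2}]
Place $A$ and $B$ at two different levels of $Y\times S^1$. The mapping torus $M_f$ is a Dehn filling of the exterior of this link. The exterior is assembled from $e$ standard pieces, one over each cross, so it has a triangulation with at most $Cn$ tetrahedra. Simplicial volume does not increase under Dehn filling and is proportional to hyperbolic volume (see \cite{Th}, chapter 6). Thus $\vol(M_f)\le Cg$.

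Next, send each pants decomposition of $S$ to the surface on which all its curves are pinched. By the product structure recalled in section \ref{WP}, $k$ simultaneous moves displace this point by at most $C\sqrt k$. The map is therefore $C$-Lipschitz for $d_2^S$. The set on which $Q$ is pinched is convex and is isometric to the completed Teichm\"uller space of $Y$. Hence $\tau_{\WP}(f)\le C\tau_2^S(f)\le C\sqrt g$. Both inequalities now follow from Theorem \ref{thm1}.
\end{proof}

\section{Nets along Weil--Petersson paths}\label{nets}

From now on $S$ is closed of genus $g$. We want to model a hyperbolic metric on $S$ by a graph with $O(g)$ vertices. Collars of short geodesics can be arbitrarily long, so we first shrink them.

\subsection{A modified metric}

\begin{definition}
For a hyperbolic metric $h$ on $S$, with length element $ds$, set
\[w(x)=\min\{1,\sinh\inj(x)\}.\]
Let $\rho$ be the length metric defined by $w\,ds$.
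\end{definition}

We write $B_h$ and $B_\rho$ for balls in the two metrics. Note that $\rho\le d_h$. Area always means hyperbolic area.

\begin{lemma}\label{balls}
The following hold for every closed hyperbolic surface.
\begin{enumerate}
\item The function $\log w$ is $1$-Lipschitz for $d_h$.
\item The unit disc around a lift of $x$ to the universal cover projects to $S$ with multiplicity at most $C/w(x)$.
\item The area of $B_\rho(x,r)$ lies between two positive constants which depend only on $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
A deck transformation $\phi$ with translation length $\lambda$ satisfies
\[\sinh\tfrac12d(\tilde x,\phi\tilde x)=\sinh(\lambda/2)\cosh d(\tilde x,\operatorname{axis}\phi).\]
Taking the minimum over $\phi\ne1$ gives (1).

The formula also shows that $\sinh\frac12d(\tilde x,\phi^k\tilde x)\ge|k|\,w(x)$. By the Margulis lemma, the deck transformations which move a point by less than a universal constant $\varepsilon$ lie in a cyclic group. So a disc of radius $\varepsilon/2$ contains at most $C/w(y)$ lifts of a point $y$. Covering the unit disc by such discs and using (1), we get (2).

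For the lower bound in (3) we may assume that $r\le1$ and $B_\rho(x,r/2)\ne S$. Follow a minimizing $h$-geodesic from $x$ to a point outside $B_\rho(x,r/2)$, until it first leaves this ball. Mark points $x=x_0,x_1,\dots$ on this segment at intervals of $h$-length $r/10$. The segment has $\rho$-length at least $r/2$, so $\sum w(x_i)\ge1$ by (1). The balls $B_h(x_i,r/20)$ are disjoint and lie in $B_\rho(x,r)$. By (2), their areas are at least $c\,r^2w(x_i)$. This proves the lower bound.

For the upper bound, first consider $B_\rho(x,1/4)$. If $w<1$ on this connected set, then it lies in the standard collar of a closed geodesic of some length $\lambda$ (see \cite{Bu}, Theorem 4.1.6). The collar has area $2\lambda/\sinh(\lambda/2)\le4$. Otherwise $w\ge1/2$ on the ball, since $w$ is $1$-Lipschitz for $\rho$ by (1). The ball then lies in $B_h(x,1/2)$, and again has area at most $4$.

Comparing with the lower bound for radius $1/16$, we see that every $\rho$-ball of radius $3/16$ is covered by $C$ balls of radius $1/8$. As $\rho$ is a length metric, a ball of radius $1/8+j/16$ is covered by $C^j$ balls of radius $1/8$, by induction on $j$. This proves the upper bound.
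\end{proof}

By (3), a set which is $\frac12$-separated for $\rho$ has at most $Cg$ points, and the number of its points in a $\rho$-ball is bounded in terms of the radius.

\begin{lemma}\label{variation}
Let $(h_t)_{0\le t\le1}$ be a horizontal path, with modified metrics $\rho_t$. The functions $t\mapsto\rho_t(x,y)$ are Lipschitz, uniformly in $x,y\in S$. If $Z\subset S$ is finite, then for almost every $t$ at which $Z$ is $\frac12$-separated for $\rho_t$ we have
\[\sum_{\substack{x,y\in Z\\ \rho_t(x,y)\le12}}|\partial_t\rho_t(x,y)|\le C\sqrt g\,\|\dot h_t\|.\]
\end{lemma}

\begin{proof}
The metrics $h_t$ and $h_{t'}$ are $(1+O(|t-t'|))$-bi-Lipschitz, with an implied constant depending on the path. The same estimate then holds for the ratio $w_t/w_{t'}$ and for $\rho_t/\rho_{t'}$. This proves the first assertion.

Fix $t$ and omit it from the notation. The function $\sigma$ is the pointwise norm of a holomorphic quadratic differential. The mean value inequality on the universal cover and Lemma \ref{balls}(2) give $w(z)\sigma(z)\le C\int_{B_h(z,1)}\sigma$. Let $\sigma^*(z)$ be the supremum of $\sigma$ on $B_h(z,1)$. By Lemma \ref{balls}(1),
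\begin{equation}\label{mean}
w(z)\sigma^*(z)\le C\int_{B_h(z,2)}\sigma.
\end{equation}

If $w(z)<1$, then the shortest essential loop at $z$ lies in $B_h(z,1)$. Measuring this loop in the metric $h_{t'}$, we find that
\[w_{t'}(z)\le w(z)\bigl(1+|t'-t|\,(C\sigma^*(z)+o(1))\bigr)\qquad\text{as }t'\to t,\]
uniformly in $z$. If $w(z)=1$, this is trivial. The length element of $h_{t'}$ satisfies the same kind of bound. Let $\eta$ be a shortest path from $x$ to $y$ for $\rho$. Measuring $\eta$ at time $t'$ gives
\[\rho_{t'}(x,y)\le\rho(x,y)+|t'-t|\Bigl(C\int_\eta w\sigma^*\,ds+o(1)\Bigr).\]
This holds on both sides of $t$. So $|\partial_t\rho_t(x,y)|\le C\int_\eta w\sigma^*\,ds$ whenever the derivative exists.

The part of $\eta$ in any ball $B_h(z,2)$ has bounded $h$-length. Indeed, $w$ is comparable to $w(z)$ on the ball, so the first and last points of $\eta$ in its closure are at $\rho$-distance at most $Cw(z)$, and $\eta$ is minimizing. If $\rho(x,y)\le12$, then \eqref{mean} and Fubini's theorem now give
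\[|\partial_t\rho_t(x,y)|\le C\int_{B_\rho(x,14)}\sigma.\]

Sum over the pairs in the statement. Each $x\in Z$ occurs in boundedly many pairs, and the balls $B_\rho(x,14)$ have bounded overlap. The sum is therefore at most $C\int_S\sigma$. Since $S$ has area $4\pi(g-1)$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Net graphs}

\begin{definition}
A \emph{net graph} for $h$ is a simple graph with vertex set $Z\subset S$ such that, for the metric $\rho$:
\begin{enumerate}
\item distinct vertices are at distance at least $1$, and every point of $S$ is at distance less than $2$ from a vertex;
\item vertices at distance at most $10$ are adjacent, and adjacent vertices are at distance at most $11$.
\end{enumerate}
\end{definition}

A net graph has at most $Cg$ vertices and universally bounded degree. Since $\rho$ is a length metric, two vertices at $\rho$-distance at most $r$ are joined by a path of at most $r+1$ edges.

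\begin{proposition}\label{reach}
Let $X\in\MM_g$ and $\ell\ge0$. There is a list of at most $\exp(C(g+\ell\sqrt g))$ graphs such that every surface at Weil--Petersson distance at most $\ell$ from $X$ has a net graph isomorphic to one on the list.
\end{proposition}

\begin{proof}
Represent $X$ by a metric $h_0$. Fix a maximal $2$-separated set $Z_0$ for $\rho_0$, and join its points at distance at most $10$. This gives a net graph $G_0$, whose ports we label arbitrarily. Let $(h_t)_{0\le t\le1}$ be a horizontal path of length at most $\ell+1$ starting at $h_0$. By Lemma \ref{count}, it suffices to derive a net graph for $h_1$ from $G_0$ in $C(g+\ell\sqrt g)$ steps, using a universal finite list of rules.

\smallskip
\noindent\emph{The sequence of graphs.}
Choose $0=t_0<\dots<t_m=1$ so that $|\rho_t-\rho_{t_i}|\le1/10$ on $S\times S$ for $t\in[t_i,t_{i+1}]$. Suppose that we have a net graph $G_i$ at time $t_i$, with vertex set $Z_i$. We modify it as follows, measuring distances at time $t_{i+1}$.
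\begin{enumerate}
\item[(a)] While two vertices are at distance less than $1$, remove one of them with its edges.
\item[(b)] While some point is at distance at least $2$ from all vertices, add it as a new vertex.
\item[(c)] Remove the edges whose ends are at distance greater than $11$.
\item[(d)] Join all nonadjacent vertices at distance at most $10$.
\end{enumerate}
The result is a net graph $G_{i+1}$ at time $t_{i+1}$. A point which is removed and later added again counts as a new vertex.

\smallskip
\noindent\emph{The number of changes.}
The set $Z_i$ is $\frac12$-separated throughout $[t_i,t_{i+1}]$. By Lemma \ref{variation},
\[I=\sum_i\int_{t_i}^{t_{i+1}}\sum_{\substack{x,y\in Z_i\\ \rho_t(x,y)\le12}}|\partial_t\rho_t(x,y)|\,dt\le C(\ell+1)\sqrt g.\]

Suppose that a pair $x,y$ causes a removal in (a). When the younger of the two vertices appeared, their distance was at least $2$. It has since dropped below $1$, while both were vertices. So the pair contributes at least $1$ to $I$, and it causes only one such removal. Hence (a) removes at most $I$ vertices in all.

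Similarly, the ends of an edge removed in (c) were at distance at most $10$ when the edge appeared. They contribute at least $1$ to $I$ during the life of this edge. Successive edges between the same vertices have disjoint lives, so (c) removes at most $I$ edges in all.

Since degrees are bounded, at most $CI$ vertices and edges are removed altogether. The graph $G_m$ has at most $Cg$ vertices and edges, so at most $C(I+g)$ are added.

\smallskip
\noindent\emph{The changes are local.}
We pass from $G_i$ to $G_{i+1}$ by making the additions first. Attach each new vertex by an auxiliary edge to a point of $Z_i$ at $\rho_{t_i}$-distance less than $2$. The ends of each edge which remains to be added are then joined by a path of at most $20$ edges in the current graph. Add these edges. Then delete the edges which do not belong to $G_{i+1}$, and finally the isolated vertices which do not belong to $Z_{i+1}$.

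All intermediate graphs have their vertices in $Z_i\cup Z_{i+1}$ and have edges of length at most $12$. Their degrees are therefore universally bounded. We have used four operations: adding a pendant vertex, joining the ends of an embedded path of length at most $20$, deleting an edge, and deleting an isolated vertex. For bounded degree they are given by a finite list of rules. The total number of steps is at most $C(I+g)\le C(g+\ell\sqrt g)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $H$ be a connected trivalent graph with $2g-2$ vertices. Let $X_H\in\MM_g$ be a surface obtained by gluing hyperbolic pairs of pants with boundary lengths $1$ according to $H$.

We claim that a given graph $G$ is isomorphic to a net graph of $X_H$ for at most $C^g$ graphs $H$. Assign to each pair of pants of $X_H$ a vertex of the net at $\rho$-distance less than $2$ from it. The pants have bounded diameter and area $2\pi$. By Lemma \ref{balls}(3), boundedly many of them are assigned to any one vertex. Moreover, adjacent pants are assigned vertices at bounded distance in $G$. So $H$ is determined by the number of pants at each vertex of $G$, together with one of boundedly many choices for each of the three neighbours of each pair of pants. As $G$ has at most $Cg$ vertices, the claim follows.

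Now fix any $X\in\MM_g$ and let $\ell=\max_Hd_{\WP}(X,X_H)$. By Lemma \ref{trivalent}(2) there are at least $C^{-g}g^g$ graphs $H$. The claim and Proposition \ref{reach} give
\[g^g\le\exp\bigl(C(g+\ell\sqrt g)\bigr).\]
Hence $\ell\ge c\sqrt g\log g$ for large $g$. After decreasing $c$, the lower bound on the diameter holds for all $g\ge2$. Together with the upper bound of \cite{CP}, this proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \emph{Small 3-manifolds of large genus}, Geom. Dedicata 102 (2003), 53--64.

\bibitem{Ara} J. Aramayona, \emph{Simplicial embeddings between pants graphs}, Geom. Dedicata 144 (2010), 115--128.

\bibitem{ALPS} J. Aramayona, C. Lecuire, H. Parlier and K. J. Shackleton, \emph{Convexity of strata in diagonal pants graphs of surfaces}, Publ. Mat. 57 (2013), 219--237.

\bibitem{APS1} J. Aramayona, H. Parlier and K. J. Shackleton, \emph{Totally geodesic subgraphs of the pants complex}, Math. Res. Lett. 15 (2008), 309--320.

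\bibitem{APS2} J. Aramayona, H. Parlier and K. J. Shackleton, \emph{Constructing convex planes in the pants complex}, Proc. Amer. Math. Soc. 137 (2009), 3523--3531.

\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006), 1523--1578.

\bibitem{Br1} J. Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003), 495--535.

\bibitem{Br2} J. Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. 11 (2003), 987--999.

\bibitem{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progress in Mathematics 106, Birkh\"auser, 1992.

\bibitem{CP} W. Cavendish and H. Parlier, \emph{Growth of the Weil--Petersson diameter of moduli space}, Duke Math. J. 161 (2012), 139--171.

\bibitem{DP} V. Disarlo and H. Parlier, \emph{The geometry of flip graphs and mapping class groups}, Trans. Amer. Math. Soc. 372 (2019), 3809--3844.

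\bibitem{FN} L. Funar and M. Nguyen, \emph{On the automorphism group of the asymptotic pants complex of an infinite surface of genus zero}, arXiv:1308.6143.

\bibitem{GPY} L. Guth, H. Parlier and R. Young, \emph{Pants decompositions of random surfaces}, Geom. Funct. Anal. 21 (2011), 1069--1090.

\bibitem{HT} A. Hatcher and W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology 19 (1980), 221--237.

\bibitem{LTZ} M. Li, J. Tromp and L. Zhang, \emph{On the nearest neighbour interchange distance between evolutionary trees}, J. Theoret. Biol. 182 (1996), 463--467.

\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava, \emph{Interlacing families IV: bipartite Ramanujan graphs of all sizes}, SIAM J. Comput. 47 (2018), 2488--2509.

\bibitem{Mar} D. Margalit, \emph{Automorphisms of the pants complex}, Duke Math. J. 121 (2004), 457--479.

\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

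\bibitem{Pen} R. C. Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988), 179--197.

\bibitem{RT} K. Rafi and J. Tao, \emph{The diameter of the thick part of moduli space and simultaneous Whitehead moves}, Duke Math. J. 162 (2013), 1833--1876.

\bibitem{STT} D. Sleator, R. Tarjan and W. Thurston, \emph{Short encodings of evolving structures}, SIAM J. Discrete Math. 5 (1992), 428--450.

\bibitem{TZ} S. J. Taylor and A. Zupan, \emph{Products of Farey graphs are totally geodesic in the pants graph}, J. Topol. Anal. 8 (2016), 287--311.

\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem{Tr} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Lectures in Mathematics ETH Z\"urich, Birkh\"auser, 1992.

\bibitem{Wol} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII, International Press, 2003, 357--393.

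\end{thebibliography}

\end{document}
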